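\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\title{Bi-Lipschitz parameterizations of surfaces with critically integrable curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Toro proved that the graph of a $W^{2,2}$ function on $\R^2$ is a bi-Lipschitz image of the plane. We prove the same for graphs of $W^{2,d}$ functions on $\R^d$ in every dimension $d\ge3$. The result follows from a new criterion for Reifenberg flat sets, in which the usual pointwise bound on the beta-squared sum is replaced by a bound on its averages over one-dimensional measures. The criterion also gives a bi-Lipschitz form of Allard's theorem for integral $d$-varifolds with mean curvature in $L^d$. By the same method, $e^{du}$ is comparable to the Jacobian of a quasiconformal map of $\R^d$ whenever $\nabla u\in L^d$.
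\end{abstract}

\textbf{Mathematics Subject Classification:} 28A75, 49Q15, 30C65

\tableofcontents

\section{Introduction}

\subsection{Overview}
Most of first-order calculus passes from Euclidean space to any surface with bi-Lipschitz coordinates. It is therefore useful to know how much control of curvature is needed to produce such coordinates.

\begin{definition}[bi-Lipschitz maps]
A map $F$ between subsets of Euclidean spaces is \textit{$L$-bi-Lipschitz} if $L^{-1}|x-y|\le|F(x)-F(y)|\le L|x-y|$ for all $x,y$. Two sets are \textit{bi-Lipschitz equivalent} if some such map carries one onto the other.
\end{definition}

If $f:\R^d\to\R$ has second derivatives in $L^q$ with $q>d$, then its graph is $C^1$. At the scale invariant exponent $q=d$ the gradient may be unbounded, so $x\mapsto(x,f(x))$ need not be Lipschitz. Toro found that in the plane there is a better parameterization.

\begin{theorem}[\cite{Tor94}]\label{t:toro}
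The graph of any $f\in W^{2,2}(\R^2)$ is bi-Lipschitz equivalent to $\R^2$.
\end{theorem}

M\"uller and \v Sver\'ak \cite{MS95} gave a second proof using conformal coordinates. Two-dimensional relatives of Theorem \ref{t:toro} are known for surfaces with small total curvature \cite{BL03}, for varifolds with mean curvature in $L^2$ \cite{BZ22}, and for metrics $e^{2u}|dx|^2$ with $\nabla u\in L^2$ \cite{BHS04}. To our knowledge the following question has remained open since Toro's work.

\begin{question}\label{q:main}
For $d\ge3$, is the graph of every $f\in W^{2,d}(\R^d)$ bi-Lipschitz equivalent to $\R^d$?
\end{question}

Conformal coordinates do not exist in general when $d\ge3$. The standard substitute is Reifenberg's construction, whose hypotheses are stated in terms of the following quantities.

\begin{definition}[beta numbers]
Let $E\subseteq\R^n$ be closed, let $1\le d<n$, and let $B=B(z,t)$ be an open ball. With $P$ ranging over affine $d$-planes, put
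\begin{align*}
\beta_E(z,t)&=\frac1t\inf_P\sup_{y\in E\cap B}\dist(y,P),\\
b\beta_E(z,t)&=\frac1t\inf_P\max\Big\{\sup_{y\in E\cap B}\dist(y,P),\ \sup_{y\in P\cap B}\dist(y,E)\Big\}.
\end{align*}
We set $\beta_E(z,t)=0$ if $E\cap B=\varnothing$.
\end{definition}

\begin{theorem}[cf. \cite{Tor95}, \cite{DT12}]\label{t:DT}
There is $\e(n)>0$ with the following property. Suppose $0\in E$, $b\beta_E(x,r)\le\e$ for all $x\in E$ and $r>0$, and
\begin{equation}\label{e:jones}
\sup_{x\in E}\int_0^1\beta_E(x,t)^2\,\frac{dt}{t}<\infty.
\end{equation}
Then $E$ agrees in $B(0,1)$ with a bi-Lipschitz image of $\R^d$.
\end{theorem}

This does not answer Question \ref{q:main}, because curvature in $L^d$ controls only the $d$-th powers of the beta numbers. For example, let $\psi\ne0$ be smooth and supported in $\{1<|x|<2\}$, and let $f(x)=\sum_{k\ge1}k^{-1/2}4^{-k}\psi(4^kx)$. Then $f\in W^{2,d}$ for $d\ge3$, while the integral in \eqref{e:jones} diverges at the origin. Our first result says that it is enough to control this integral on average over one-dimensional sets.

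\begin{definition}[linear growth]
A Borel measure $\mu$ on $\R^n$ has \textit{linear growth} if $\mu(B(z,t))\le t$ for every ball.
\end{definition}

\begin{maintheorem}\label{t:A}
Let $1\le d<n$. There are $\e_0(n),C(n)>0$ such that the following holds. Let $E\subseteq\R^n$ be closed, $0\in E$, $R>0$ and $\e\le\e_0$. Suppose that for all $x\in E\cap B(0,R)$ and $0<r\le R$,
\begin{enumerate}[label=(\roman*)]
\item $b\beta_E(x,r)\le\e$,\label{i:flat}
\item $\displaystyle\int_{B(x,r)}\int_0^r\beta_E(z,t)^2\,\frac{dt}{t}\,d\mu(z)\le\e^2r$ for every $\mu$ of linear growth.\label{i:pack}
\end{enumerate}
Then there is a $(1+C\e^2)$-bi-Lipschitz map $F:E\cap\overline B(0,R/1000)\to\R^d$ with $F(0)=0$ whose image contains $B(0,R/5000)$. If the hypotheses hold for every $R$, then there is a $(1+C\e^2)$-bi-Lipschitz map of $E$ onto $\R^d$.
\end{maintheorem}

If the integral in \eqref{e:jones} is uniformly small, then \ref{i:pack} holds at small scales. Unlike \eqref{e:jones}, however, condition \ref{i:pack} allows the integral to diverge at some points. This lets us answer Question \ref{q:main}.

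\begin{maintheorem}\label{t:B}
Let $d\ge2$ and let $f\in W^{2,d}_{\rm loc}(\R^d)$ be continuous with $D^2f\in L^d(\R^d)$. Then the graph of $f$ is bi-Lipschitz equivalent to $\R^d$. If $\|D^2f\|_{L^d}\le\e_0(d)$, the constant is at most $1+C(d)\|D^2f\|_{L^d}^2$.
\end{maintheorem}

In fact the mean curvature alone suffices, in any codimension. Allard's theorem \cite{All72} gives $C^{1,\alpha}$ regularity when $H\in L^q$ with $q>d$. At $q=d$, Bi and Zhou \cite{BZ22} obtained bi-Lipschitz regularity for $d=2$. We obtain it for all $d$. Here $\omega_d$ is the volume of the unit ball of $\R^d$.

\begin{maintheorem}\label{t:C}
Let $2\le d<n$ and $\delta>0$. There are $\e,c>0$, depending only on $n$ and $\delta$, such that the following holds. Let $V$ be an integral $d$-varifold in $B(0,1)\subseteq\R^n$ with weight measure $\nu$, support $E\ni0$, and generalized mean curvature $H$. If
$$\nu(B(0,1))\le(1+\e)\omega_d\quad\text{and}\quad\|H\|_{L^d(\nu)}\le\e,$$
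then there is a $(1+\delta)$-bi-Lipschitz map $F:E\cap\overline B(0,c)\to\R^d$ with $F(0)=0$ whose image contains $B(0,c/5)$.
\end{maintheorem}

By rescaling, an integral $d$-varifold with $H\in L^d_{\rm loc}$ is a Lipschitz manifold near each point of density one.

The method also applies to the quasiconformal Jacobian problem of David and Semmes \cite{DS90}, which asks which weights are comparable to the Jacobian of a quasiconformal map.

\begin{maintheorem}\label{t:D}
Let $d\ge2$ and $d-1<p\le d$. There are $\e_0(d,p),C(d,p)>0$ such that if $\e\le\e_0$ and $u\in W^{1,p}_{\rm loc}(\R^d)$ satisfies
\begin{equation}\label{e:morrey}
\int_{B(x,R)}|\nabla u|^p\le\e^pR^{d-p}\quad\text{for all balls},
\end{equation}
then there is a quasiconformal homeomorphism $F$ of $\R^d$ with $|DF-e^uI|\le C\e e^u$ almost everywhere. If $\nabla u\in L^d(\R^d)$, with no smallness assumed, then $e^{du}$ is comparable almost everywhere to the Jacobian of a quasiconformal map.
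\end{maintheorem}

Bonk, Heinonen and Saksman proved the last statement for $d=2$ in \cite{BHS04}. In \cite{BHS08} they treated logarithmic potentials of measures with small total variation in all dimensions; these potentials satisfy \eqref{e:morrey} for $p<d$. Under \eqref{e:morrey}, Costea \cite{Cos07} proved the weaker conclusion that $e^{du}$ is a strong $A_\infty$ weight.

Apart from Theorem \ref{t:DT}, the closest parameterization results that we know in higher dimensions assume more than critical integrability. Heinonen and Sullivan \cite{HS02} and Heinonen and Keith \cite{HK11} obtain coordinates from a coframe whose exterior derivative is bounded. Martino and Rivi\`ere \cite{MR25} extend \cite{MS95} to even $d$ when the second fundamental form is small in $W^{d/2-1,2}$, which for $d>2$ is a strictly smaller space than $L^d$.

\subsection{Outline of the paper and of the proofs}
Section \ref{s:prelim} fixes notation. Section \ref{s:chains} gives a condition under which a family of linear maps is close to the derivative of a map. Section \ref{s:frames} constructs such a family on a Reifenberg flat set. Theorem \ref{t:A} is proved in Section \ref{s:A}, Theorems \ref{t:B} and \ref{t:C} in Section \ref{s:BC}, and Theorem \ref{t:D} in Section \ref{s:D}. The appendix contains the varifold estimates.

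Part of our argument resembles Krandel's work \cite{Kra22} on a higher-dimensional form of Jones's Lipschitz decomposition theorem \cite{Jon90}. Krandel replaces Jones's conformal map by the David--Toro parameterization $g$. Horizontal and vertical estimates show that $Dg(z)Dg(w)^{-1}$ stays near the identity while the beta-squared sum and the tilt stay small, and a Carleson packing condition pays for the scales and locations where this fails. We use similar estimates and a packing condition in place of the conformal map of \cite{MS95}.

The difficulty is that $Dg$ can degenerate where \eqref{e:jones} fails. We therefore discard $g$ and keep only a field of isometries $\Theta_k(x)$, similar to the fields $R_k$ in \cite{DT12}. These cannot degenerate, and their relative change obeys horizontal and vertical estimates that are quadratic in $\beta$. They need not be the derivative of any map. They are, however, uniformly close to a derivative if their circulation around every closed chain of points is small compared with its length. Cutting off loops reduces this to chains that carry a measure of linear growth. The only packing condition we need is thus the one-dimensional condition \ref{i:pack}.

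The last step has linear antecedents. The circulation bound is an analogue of an inequality of Bourgain, Brezis and Mironescu \cite{BBM04} for $W^{1,d}$ vector fields, and approximation by a derivative is analogous to the dual statement of Bourgain and Brezis \cite{BB07}. Hernandez and Spector \cite{HSp24} use a surgery on curves to reduce to the case of linear growth. Formula \eqref{e:potential} is the classical one of McShane and Rockafellar.

\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
The letter $C$ and the symbols $\lesssim$, $\simeq$ and $O(\cdot)$ involve constants that depend only on the dimensions, unless we say otherwise. Matrices carry the operator norm. We write $\pi_P$ for the orthogonal projection onto the linear subspace parallel to a plane $P$, and $\pi^\perp=I-\pi$. Orthogonal projections of equal rank satisfy $|\pi-\sigma|=|\pi^\perp\sigma|$.

We write $\beta=\beta_E$. By compactness of the set of planes meeting a closed ball, the infimum defining $\beta$ is attained and $\beta$ is lower semicontinuous. Also,
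\begin{equation}\label{e:mono}
t\,\beta(z,t)\le t'\beta(z',t')\quad\text{if }B(z,t)\subseteq B(z',t').
\end{equation}

\subsection{Planes and frames}
\begin{lemma}[angles]\label{l:angle}
Let $y\in E$ and $b\beta_E(y,t)\le\e$, with $\e$ small in terms of $n$. If $E\cap B(y,t)$ lies within distance $\eta t$ of each of two $d$-planes $P$ and $P'$, then $|\pi_P-\pi_{P'}|\lesssim\eta$.
\end{lemma}
\begin{proof}
Bilateral flatness gives $y_1,\dots,y_d\in E\cap B(y,t)$ such that the vectors $v_l=2(y_l-y)/t$ are within $C\e$ of an orthonormal family. Let $W$ be their span. Since $|\pi_P^\perp v_l|\le4\eta$, we have $|\pi_P-\pi_W|=|\pi_P^\perp\pi_W|\lesssim\eta$. The same holds for $P'$.
\end{proof}

\begin{definition}[frames]
A \textit{frame} for an orthogonal projection $\pi$ of rank $d$ is a linear map $\Theta:\R^n\to\R^d$ with $\Theta\Theta^T=I$ and $\Theta^T\Theta=\pi$.
\end{definition}

\begin{lemma}[quadratic errors]\label{l:quad}
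Let $\Theta,\Theta'$ be frames for $\pi,\pi'$. Suppose the orthogonal projections $\pi,\pi',\sigma,\sigma'$ are pairwise within distance $\theta$. Then
$$|\Theta\sigma\sigma'\Theta'^T-\Theta\Theta'^T|\le2\theta^2.$$
\end{lemma}
\begin{proof}
Since $I-\sigma\sigma'=\sigma^\perp+\sigma\sigma'^\perp$, we have
$$\Theta(I-\sigma\sigma')\Theta'^T=\Theta(\pi\sigma^\perp)(\sigma^\perp\pi')\Theta'^T+\Theta(\sigma\sigma'^\perp)(\sigma'^\perp\pi')\Theta'^T.$$
Each factor in parentheses on the right has norm at most $\theta$.
\end{proof}

\section{Preliminaries on chains}\label{s:chains}
In this section $X\subseteq\R^n$ carries a metric $\rho$, which need not be the Euclidean one. Let $\lambda^{-1}\ge2$ be an integer and put $r_k=\lambda^k$. The index $k$ runs either over $\Z$ or over the nonnegative integers. In the second case we assume $\diam_\rho X\le1/4$. Let $k(x,y)$ be the largest $k$ with $\rho(x,y)\le r_k$, and let $k(x,x)=\infty$. Constants in this section depend on $d$ and $\lambda$.

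\begin{definition}[taut chains and sparse sets]
A \textit{chain} is a sequence $\gamma=(x_0,\dots,x_m)$ in $X$ whose consecutive points are distinct. It is \textit{closed} if $x_0=x_m$. Put $s_i=\sum_{l<i}\rho(x_l,x_{l+1})$, and call $L=s_m$ the \textit{length}. The chain is \textit{taut} if
$$s_j-s_i\le3\rho(x_i,x_j)\quad\text{for all }i<j\text{ with }(i,j)\ne(0,m).$$
A set $V\subseteq\{0,\dots,m\}$ is \textit{$r$-sparse} if each closed interval of length $r$ contains at most $8$ of the numbers $s_i$, $i\in V$.
\end{definition}

A taut chain has $L\le4\diam_\rho X$. So, if $m\ge1$, there is an index $k_0$ with
\begin{equation}\label{e:k0}
r_{k_0+1}<L\le r_{k_0}.
\end{equation}
An $r$-sparse set with $r<L$ has at most $16L/r$ elements. The goal of this section is the following result.

\begin{proposition}\label{p:int}
Suppose that for each $k$ and each $x\in X$ we are given a linear map $\Theta_k(x):\R^n\to\R^d$ and a number $\kappa_k(x)\in[0,\kappa]$ with these properties.
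\begin{enumerate}[label=(\alph*)]
\item\label{i:var} If $j\in\{k,k+1\}$ and $y,y',y''\in X$ are within $\rho$-distance $r_k$ of $x$, then
$$|(\Theta_j(y)-\Theta_k(x))(y''-y')|\le\kappa_k(x)r_k.$$
\item\label{i:sum} For every taut chain and every choice of $r_k$-sparse sets $V_k$,
$$\sum_{k>k_0}r_k\sum_{i\in V_k}\kappa_k(x_i)\le\kappa L.$$
\end{enumerate}
Then there is $F:X\to\R^d$ such that, for all $x\ne y$,
\begin{equation}\label{e:F}
|F(y)-F(x)-\Theta_{k(x,y)}(x)(y-x)|\le C\kappa\rho(x,y).
\end{equation}
\end{proposition}

\subsection{Circulation along taut chains}
Define antisymmetric functions on $X\times X$ by
$$c_k(x,y)=\tfrac12\big(\Theta_j(x)+\Theta_j(y)\big)(y-x),\qquad j=\min\{k,k(x,y)\}.$$
These do not depend on $k$ once $k\ge k(x,y)$. Call the final value $c(x,y)$, with $c(x,x)=0$. By \ref{i:var} we have $|c_{k+1}-c_k|\le2\kappa r_k$, and so
\begin{equation}\label{e:tail}
|c-c_k|\le4\kappa r_k.
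\end{equation}
For a chain, write $c(\gamma)=\sum_lc(x_l,x_{l+1})$.

\begin{lemma}\label{l:taut}
Every taut chain satisfies $|c(\gamma)-c(x_0,x_m)|\le C_0\kappa L$, where $C_0=C_0(\lambda)$.
\end{lemma}
\begin{proof}
Put $V_{k_0}=\{0,m\}$. For $k>k_0$, let $V_k$ consist of $0$, $m$, and both indices $i,i+1$ whenever $[s_i,s_{i+1})$ contains a multiple of $r_k$. These sets increase with $k$ because $\lambda^{-1}$ is an integer. They are $r_k$-sparse: a closed interval of length $r_k$ contains at most two of the selected intervals $[s_i,s_{i+1})$, and at most two more have just one endpoint in it.

Call a pair $i<i'$ of consecutive elements of $V_k$ a \textit{step} of $V_k$. Let $S_k$ be the sum of $c_k(x_i,x_{i'})$ over all steps. For large $k$, every index belongs to $V_k$ and $S_k=c(\gamma)$. Also $|S_{k_0}-c(x_0,x_m)|\le C\kappa L$ by \eqref{e:tail} and \eqref{e:k0}. We compare $S_k$ with $S_{k+1}$ one step of $V_k$ at a time.

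Suppose $s_{i'}-s_i>r_k$. Then $k>k_0$, and $[s_i,s_{i'})$ contains a multiple of $r_k$, which forces $i'=i+1$. This pair is also a step of $V_{k+1}$. Since $\rho(x_i,x_{i'})>r_k$, both $c_k$ and $c_{k+1}$ equal $c$ on it. It contributes nothing to $S_{k+1}-S_k$.

Suppose instead that $s_{i'}-s_i\le r_k$. The step splits into at most $8/\lambda$ steps $(l,l')$ of $V_{k+1}$. All the points involved are within distance $r_k$ of one another, so \ref{i:var} gives
$$|c_{k+1}(x_l,x_{l'})-\Theta_k(x_i)(x_{l'}-x_l)|\le\kappa_k(x_i)r_k.$$
The vectors $\Theta_k(x_i)(x_{l'}-x_l)$ add up to $\Theta_k(x_i)(x_{i'}-x_i)$, which is within $\kappa_k(x_i)r_k$ of $c_k(x_i,x_{i'})$.

Therefore $|S_{k+1}-S_k|\le Cr_k\sum_{i\in V_k}\kappa_k(x_i)$. For $k=k_0$ this is at most $C\kappa L$, and the sum over $k>k_0$ is at most $C\kappa L$ by \ref{i:sum}.
\end{proof}

\subsection{Closed chains}
\begin{lemma}\label{l:closed}
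Every closed chain satisfies $|c(\gamma)|\le\frac32C_0\kappa L$.
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. For $m>0$, the inequality $s_j-s_i>3\rho(x_i,x_j)$ holds for $(i,j)=(0,m)$. Choose a pair satisfying it with $j-i$ minimal. Then $j-i\ge2$, and $(x_i,\dots,x_j)$ is a taut chain of length $L'=s_j-s_i$.

Replace this subchain by $(x_i,x_j)$, or by a single point if $x_i=x_j$. The new closed chain has fewer points, and its length is at most $L-\frac23L'$. By induction and Lemma \ref{l:taut},
$$|c(\gamma)|\le\tfrac32C_0\kappa\big(L-\tfrac23L'\big)+C_0\kappa L'=\tfrac32C_0\kappa L.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:int}]
Fix $o\in X$ and put $\delta=\frac32C_0\kappa$. Let $c^1,\dots,c^d$ be the components of $c$, and define
\begin{equation}\label{e:potential}
F^l(x)=\inf\{c^l(\gamma)+\delta L(\gamma):\gamma\text{ is a chain from }o\text{ to }x\}.
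\end{equation}
Closing up a chain and applying Lemma \ref{l:closed} shows that $F^l(x)\ge c^l(o,x)-\delta\rho(o,x)$, so $F^l$ is finite. Appending a point to a chain gives $F^l(y)\le F^l(x)+c^l(x,y)+\delta\rho(x,y)$. Exchanging $x$ and $y$, we obtain
$$|F^l(y)-F^l(x)-c^l(x,y)|\le\delta\rho(x,y).$$
Finally, if $k=k(x,y)$, then $|c(x,y)-\Theta_k(x)(y-x)|\le\kappa r_k\le\lambda^{-1}\kappa\rho(x,y)$ by \ref{i:var}.
\end{proof}

\section{Controlling the change in a field of frames}\label{s:frames}
Assume hypothesis \ref{i:flat} of Theorem \ref{t:A}, and rescale so that $R=100$. Let $X=E\cap\overline B(0,1/10)$ with the Euclidean metric. Let $r_k=\lambda^k$ for $k\ge0$, where the integer $\lambda^{-1}\ge4$ will be chosen in terms of $n$. We take $\e_0$ small after choosing $\lambda$. For $x\in X$, put
$$b_k(x)=\beta(x,20r_k)\le\e.$$

\subsection{The approximating planes}
For $k\ge1$, let $P_k(x)$ attain the infimum in $\beta(x,10r_k)$. For $k=0$, let $P_0(x)$ be one fixed plane attaining the infimum in $\beta(0,10)$. Write $\pi_k(x)=\pi_{P_k(x)}$.

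Let $y\in X\cap\overline B(x,4r_k)$ and $j\in\{k,k+1\}$. The ball used to define $P_j(y)$ contains $B(y,5r_j)$ and lies in $B(x,20r_k)$. By \eqref{e:mono}, the set $E\cap B(y,5r_j)$ is within $20r_kb_k(x)$ of $P_j(y)$. In particular $E\cap B(x,5r_k)$ is this close to $P_k(x)$. Lemma \ref{l:angle}, applied in $B(y,r_j)$, now gives the first of the estimates
\begin{align}
|\pi_j(y)-\pi_k(x)|&\le C\lambda^{-1}b_k(x),\label{e:tilt}\\
|\pi_k(x)^\perp(y''-y')|&\le40b_k(x)r_k\quad\text{for }y',y''\in E\cap B(x,5r_k),\label{e:height}
\end{align}
and the second is immediate. A plane that nearly attains $b\beta_E(x,2r_k)$ passes within $C\e r_k$ of $x$. By Lemma \ref{l:angle} it makes an angle at most $C\e$ with $P_k(x)$. Hence
\begin{equation}\label{e:noholes}
\dist(x+v,E)\le C\e r_k\quad\text{if }\pi_k(x)v=v\text{ and }|v|\le r_k.
\end{equation}

\subsection{The frames}
\begin{proposition}\label{p:frames}
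There are $\lambda=\lambda(n)$ and frames $\Theta_k(x)$ for $\pi_k(x)$ that satisfy condition \ref{i:var} of Proposition \ref{p:int} with
\begin{equation}\label{e:kappa}
\kappa_k(x)=C\sum_{j=0}^k2^{j-k}b_j(x)^2\lesssim\e^2.
\end{equation}
\end{proposition}

Let $\Theta_0$ be constant. Suppose $\Theta_k$ has been defined, and put
$$\alpha_k(x)=\sup\big\{|\Theta_k(y)\Theta_k(y')^T-I|:y,y'\in X\cap\overline B(x,4r_k)\big\}.$$
Take a maximal $r_k$-separated set of points $\xi\in X$. Let $\{\psi_\xi\}$ be the partition of unity on $X$ obtained by normalizing the functions $(2r_k-|\cdot-\xi|)_+$. It satisfies
\begin{equation}\label{e:pou}
\sum_\xi|\psi_\xi(y)-\psi_\xi(y')|\le C|y-y'|/r_k.
\end{equation}
Define
$$A(y)=\sum_\xi\psi_\xi(y)\Theta_k(\xi)\pi_{k+1}(y),\qquad\Theta_{k+1}(y)=\big(A(y)A(y)^T\big)^{-1/2}A(y).$$

\begin{lemma}[horizontal and vertical estimates]\label{l:hv}
Suppose $\alpha_k\le1/4$ on $X$. Then $\Theta_{k+1}(y)$ is a well-defined frame for $\pi_{k+1}(y)$. Moreover, there is $C_1(n)$ such that for $x\in X$ and $y\in X\cap\overline B(x,r_k)$,
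\begin{align}
\alpha_{k+1}(x)&\le C_1\lambda\,\alpha_k(x)+C_1\lambda^{-2}b_k(x)^2,\label{e:hor}\\
|\Theta_{k+1}(y)\Theta_k(x)^T-I|&\le C_1\alpha_k(x)+C_1\lambda^{-2}b_k(x)^2.\label{e:ver}
\end{align}
\end{lemma}
\begin{proof}
Let $y,y'\in X\cap\overline B(x,r_k)$ and write $\alpha=\alpha_k(x)$. Every $\xi$ with $\psi_\xi(y)\ne0$ or $\psi_\xi(y')\ne0$ lies in $B(x,3r_k)$. By \eqref{e:tilt}, all the projections that occur below are pairwise within $\theta=C\lambda^{-1}b_k(x)$. Put
$$G(y,y')=\sum_{\xi,\xi'}\psi_\xi(y)\psi_{\xi'}(y')\big(\Theta_k(\xi)\Theta_k(\xi')^T-I\big).$$
Then $|G|\le\alpha$, and Lemma \ref{l:quad} gives $|A(y)A(y')^T-I-G(y,y')|\le2\theta^2$. So the three matrices
$$M=A(y)A(y)^T,\qquad M'=A(y')A(y')^T,\qquad M''=A(y)A(y')^T$$
are within $\alpha+2\theta^2\le1/2$ of $I$. In particular, $\Theta_{k+1}(y)$ is defined. Its rows are orthonormal and lie in the range of $\pi_{k+1}(y)$, so it is a frame.

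By \eqref{e:pou}, the three matrices differ from one another by at most
$$\Delta=C\alpha|y-y'|/r_k+4\theta^2.$$
The map $M\mapsto M^{-1/2}$ is Lipschitz on the symmetric matrices with $|M-I|\le1/2$. Therefore
$$\Theta_{k+1}(y)\Theta_{k+1}(y')^T=M^{-1/2}M''M'^{-1/2}=I+O(\Delta).$$
Taking $y,y'\in\overline B(x,4r_{k+1})$ gives \eqref{e:hor}. Lemma \ref{l:quad} with $\sigma=\sigma'=\pi_{k+1}(y)$ also gives $|A(y)\Theta_k(x)^T-I|\le\alpha+2\theta^2$. Since $M^{-1/2}=I+O(\alpha+\theta^2)$, this proves \eqref{e:ver}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:frames}]
Fix $\lambda$ with $C_1\lambda\le1/2$. Since $\alpha_0=0$, induction with \eqref{e:hor} gives
$$\alpha_k(x)\le C\sum_{j<k}2^{j-k}b_j(x)^2\le C\e^2\le1/4.$$
So the construction continues for all $k$. Let $j,y,y',y''$ be as in \ref{i:var}, and put $v=y''-y'$. Splitting $v=\pi_k(x)v+\pi_k(x)^\perp v$, we get
$$(\Theta_j(y)-\Theta_k(x))v=\big(\Theta_j(y)\Theta_k(x)^T-I\big)\Theta_k(x)v+\Theta_j(y)\big(\pi_j(y)\pi_k(x)^\perp\big)\pi_k(x)^\perp v.$$
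The first term is $O\big((\alpha_k(x)+b_k(x)^2)r_k\big)$ by \eqref{e:ver} and the definition of $\alpha_k$. The second is $O(b_k(x)^2r_k)$ by \eqref{e:tilt} and \eqref{e:height}.
\end{proof}

\section{The proof of Theorem \ref{t:A}}\label{s:A}
We keep the notation of Section \ref{s:frames} and now also assume \ref{i:pack}.

\subsection{Packing bounds along taut chains}
Fix a taut chain in $X$ of length $L>0$. For $s\in[0,L]$, let $s_{i(s)}$ be the nearest of the numbers $s_i$, breaking ties to the left. Put $\ell(s)=|s-s_{i(s)}|$. For the $s$ with $\ell(s)>0$, let $\mu_s$ be normalized Lebesgue measure on $B_s=B(x_{i(s)},\ell(s))\subseteq\R^n$. Define
$$\mu=\int_0^L\mu_s\,ds.$$
This measure is concentrated on $B(x_0,2L)$.

\begin{lemma}\label{l:growth}
We have $\mu(B(z,t))\le Ct$ for every ball.
\end{lemma}
\begin{proof}
Let $T\ge t$. If $B_s$ meets $B(z,t)$ and $\ell(s)\le T$, then $x_{i(s)}\in B(z,2T)$. By tautness, the numbers $s_i$ with $i<m$ and $x_i\in B(z,2T)$ lie in an interval of length $12T$. Allowing also for $i=m$, the set of such $s$ has measure at most $16T$. Since $\mu_s(B(z,t))\le(t/\ell(s))^n$ and $n\ge2$,
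$$\mu(B(z,t))\le16t+\sum_{l\ge1}16\cdot2^lt\cdot2^{-(l-1)n}\le Ct.\qedhere$$
\end{proof}

\begin{lemma}\label{l:packing}
The numbers \eqref{e:kappa} satisfy condition \ref{i:sum} of Proposition \ref{p:int} with $\kappa=C\e^2$.
\end{lemma}
\begin{proof}
Let $k>k_0$. For $i\in V_k$, put $I_i=[0,L]\cap[s_i-r_k,s_i+r_k]$. These intervals have length at least $r_k$, and their overlap is at most $16$. If $s\in I_i$, then $B_s\subseteq B(x_i,3r_k)$. Hence, by \eqref{e:mono},
$$b_j(x_i)\le3\beta(z,t)\quad\text{for }z\in B_s,\ j\le k,\ 23r_j\le t\le46r_j.$$
Square this and integrate in $t$, $z$ and $s$. For $k_0\le j\le k$ we obtain
$$r_k\sum_{i\in V_k}b_j(x_i)^2\lesssim J_j:=\int\int_{23r_j}^{46r_j}\beta(z,t)^2\,\frac{dt}{t}\,d\mu(z).$$
For $j<k_0$ we use $b_j\le\e$ and $r_k\#V_k\le16L$ instead. Then \eqref{e:kappa} gives
$$\sum_{k>k_0}r_k\sum_{i\in V_k}\kappa_k(x_i)\lesssim\sum_{k>k_0}\Big(2^{k_0-k}\e^2L+\sum_{j=k_0}^k2^{j-k}J_j\Big)\lesssim\e^2L+\sum_{j\ge k_0}J_j.$$
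The intervals $[23r_j,46r_j]$ are disjoint. By Lemma \ref{l:growth}, we may apply \ref{i:pack} to $\mu/C$ with $x=x_0$ and $r=46r_{k_0}$. This gives $\sum_{j\ge k_0}J_j\lesssim\e^2r_{k_0}\lesssim\e^2L$.
\end{proof}

\subsection{Bi-Lipschitz bounds and surjectivity}
\begin{proof}[Proof of Theorem \ref{t:A}]
By Proposition \ref{p:frames} and Lemma \ref{l:packing}, there is $F:X\to\R^d$ satisfying \eqref{e:F} with $\kappa=C\e^2$. Subtract a constant so that $F(0)=0$. For $k=k(x,y)$, estimate \eqref{e:height} gives
$$|\Theta_k(x)(y-x)|^2=|y-x|^2-|\pi_k(x)^\perp(y-x)|^2=(1+O(\e^2))|y-x|^2.$$
So $F$ is $(1+C\e^2)$-bi-Lipschitz.

Let $w\in\R^d$ with $|w|<1/50$, and choose $x\in X$ minimizing $t=|F(x)-w|$. Then $t\le|w|$ and $|x|\le1/20$. Suppose $t>0$, and take $k$ with $r_{k+1}<t\le r_k$. The vector $v=\Theta_k(x)^T(w-F(x))$ has length $t$ and lies in the range of $\pi_k(x)$. By \eqref{e:noholes} there is $y\in E$ with $|y-x-v|\le C\e t$. This point lies in $X$, and $|k(x,y)-k|\le1$. By \eqref{e:F} and \ref{i:var},
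$$F(y)=F(x)+\Theta_k(x)v+O(\e t)=w+O(\e t).$$
For small $\e$ this contradicts the minimality of $t$. Hence $w\in F(X)$.

If the hypotheses hold for all $R$, let $F_R$ be the corresponding maps. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly as $R\to\infty$ to a $(1+C\e^2)$-bi-Lipschitz map on $E$. It is onto, since for large $R$ each $w\in\R^d$ equals $F_R(x_R)$ for some $x_R\in E$ with $|x_R|\le2|w|$.
\end{proof}

\section{The proofs of Theorems \ref{t:B} and \ref{t:C}}\label{s:BC}
Both proofs use the following consequence of H\"older's inequality. If $d\ge2$, $\mu$ has linear growth, and $g\ge0$ satisfies $\int g^d\,d\mu\le\e^dt$, then
\begin{equation}\label{e:holder}
\int_{B(x,r)}g^2\,d\mu\le\e^2r\,(t/r)^{2/d}.
\end{equation}

\subsection{Graphs}
\begin{proof}[Proof of Theorem \ref{t:B}]
Let $E\subseteq\R^{d+1}$ be the graph, translated so that $0\in E$. Suppose first that $\e=\|D^2f\|_{L^d}$ is small. Fix $t>0$ and partition $\R^d$ into a grid of cubes $Q$ of side $t$. Put $a_Q=\|D^2f\|_{L^d(3Q)}$. By the Poincar\'e and Sobolev inequalities there is an affine function $f_Q$ with
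$$|f-f_Q|\le Cta_Q\quad\text{on }3Q.$$
Let $W_Q=(1+|\nabla f_Q|^2)^{1/2}$. If $z\in Q\times\R$, then $B(z,t)\subseteq3Q\times\R$. Comparing $E$ with the graph of $f_Q$ gives
$$b\beta_E(z,t)\lesssim a_Q\le\e,\qquad\beta(z,t)\lesssim a_Q/W_Q.$$
The second estimate holds because the distance to this plane is the vertical distance divided by $W_Q$. The first shows that \ref{i:flat} holds with $C\e$.

The oscillation of $f$ on $3Q$ is at most $CW_Qt$. So the set of $z\in Q\times\R$ for which $B(z,t)$ meets $E$ can be covered by $CW_Q$ balls of radius $t$. For any $\mu$ of linear growth it follows that
$$\int\beta(z,t)^d\,d\mu(z)\lesssim t\sum_Qa_Q^dW_Q^{1-d}\lesssim\e^dt.$$
Apply \eqref{e:holder} and integrate over $0<t<r$ against $dt/t$. This gives \ref{i:pack} with $C\e$ for all $x$ and $r$, and Theorem \ref{t:A} proves the small case.

In general, let $\chi\in C_c^\infty(B(0,2))$ equal $1$ on $B(0,1)$. Poincar\'e's inequality on the annulus $\{R<|x|<2R\}$, which is connected since $d\ge2$, gives an affine function $f_R$ such that
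$$\big\|D^2\big(f-\chi(\cdot/R)(f-f_R)\big)\big\|_{L^d}\lesssim\|D^2f\|_{L^d(\{|x|>R\})}.$$
Taking $R$ large and mollifying $\chi(\cdot/R)(f-f_R)$, we find $f_1\in C_c^\infty(\R^d)$ with $\|D^2(f-f_1)\|_{L^d}\le\e_0$. The bi-Lipschitz map $(x,y)\mapsto(x,y+f_1(x))$ carries the graph of $f-f_1$ onto the graph of $f$.
\end{proof}

\subsection{Varifolds}
In the setting of Theorem \ref{t:C}, put
$$h(z,t)=\Big(\int_{B(z,t)}|H|^d\,d\nu\Big)^{1/d}.$$
We prove the next proposition in Appendix \ref{s:app}.

\begin{proposition}\label{p:varifold}
There are $\tau\in(0,1/4)$ and $C$, depending only on $n$, with the following property. For each $\eta>0$ there are $\e\in(0,\eta)$ and $c'\in(0,1/10)$ such that, under the hypotheses of Theorem \ref{t:C},
$$b\beta_E(y,r)\le\eta\quad\text{and}\quad\beta(y,\tau r)\le\tfrac12\beta(y,r)+Ch(y,r)$$
for all $y\in E\cap B(0,c')$ and $0<r\le c'$.
\end{proposition}

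\begin{proof}[Proof of Theorem \ref{t:C}]
We check the hypotheses of Theorem \ref{t:A} for the closed set $E\cap\overline B(0,1/2)$, with $R=c'/3$ and with $C\eta$ in place of $\e$. Only \ref{i:pack} needs proof.

Let $x\in E\cap B(0,R)$, $r\le R$ and $z\in B(x,r)$. Let $y\in E$ be a point nearest to $z$, so that $|y|<c'$. Put $t_k=2\tau^kr$. For $t\le|y-z|$ we have $\beta(z,t)=0$. If $t>|y-z|$ and $\tau^{k+1}r<t\le\tau^kr$, then $B(z,t)\subseteq B(y,t_k)$, and $B(y,t_j)\subseteq B(z,2t_j)$ for $j\le k$. Iterating Proposition \ref{p:varifold} gives
$$\beta(z,t)\lesssim\beta(y,t_k)\lesssim2^{-k}\eta+\sum_{j<k}2^{j-k}h(z,2t_j).$$
By Young's inequality for sequences,
$$\int_0^r\beta(z,t)^2\,\frac{dt}{t}\lesssim\eta^2+\sum_{j\ge0}h(z,2t_j)^2.$$
If $\mu$ has linear growth, Fubini's theorem gives
$$\int h(z,t)^d\,d\mu(z)=\int|H(\xi)|^d\mu(B(\xi,t))\,d\nu(\xi)\le\e^dt.$$
By \eqref{e:holder}, the left side of \ref{i:pack} is therefore at most $C(\eta^2+\e^2)r\lesssim\eta^2r$. Choose $\eta$ small in terms of $\delta$ and take $c=R/1000$.
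\end{proof}

\section{The proof of Theorem \ref{t:D}}\label{s:D}
Constants now depend on $d$ and $p$. Put $s=d-p\in[0,1)$. Let $u(x,R)$ be the average of $u$ over $B(x,R)$, and define
$$a(x,R)=\Big(R^{-s}\int_{B(x,R)}|\nabla u|^p\Big)^{1/p}\le\e,\qquad\Phi(x,R)=Re^{u(x,R)}.$$
Poincar\'e's inequality gives
\begin{equation}\label{e:poinc}
|u(y,R')-u(x,R)|\lesssim(R/R')^d\,a(x,R)\quad\text{if }B(y,R')\subseteq B(x,R).
\end{equation}
Thus $\Phi(x,R)\simeq\Phi(y,R)$ when $|x-y|\lesssim R$. Differentiating the average gives $|R\,\partial_Ru(x,R)|\lesssim\e$, so
\begin{equation}\label{e:logder}
\frac{\partial\log\Phi(x,R)}{\partial\log R}=1+O(\e).
\end{equation}
In particular, $\Phi(x,\cdot)$ is an increasing homeomorphism of $(0,\infty)$.

\subsection{The weighted metric}
Let $\rho(x,y)$ be the infimum of
$$\sum_l\Phi\big(\tfrac12(x_l+x_{l+1}),|x_l-x_{l+1}|\big)$$
over all chains from $x$ to $y$ in $\R^d$. The next lemma is essentially Costea's theorem \cite{Cos07}. We include the proof.

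\begin{lemma}\label{l:metric}
For $x\ne y$ we have $\rho(x,y)\simeq\Phi(x,|x-y|)$. In particular, $\rho$ is a metric.
\end{lemma}
\begin{proof}
The upper bound follows from the chain $(x,y)$. For the lower bound, normalize so that $x=0$, $|y|=1$ and $u(0,1)=0$. Given a chain, keep its segments $[x_l,x_{l+1}]$ up to the first one that leaves $B(0,1)$. If one of these has length $\ell\ge1$, it alone contributes at least $C^{-1}\Phi(0,\ell)\ge C^{-1}$. So assume they all have length less than $1$. They then lie in $B(0,2)$.

Let $\sigma=(1-s)/(2p)$. For $j\ge0$, let $Z_j$ be a maximal $2^{-j}$-separated subset of $B(0,2)$. For $z\in Z_j$, call $B(z,2^{1-j})$ \textit{bad} if $a(z,2^{1-j})>2^{-j\sigma}$. Bounded overlap and \eqref{e:morrey} give
$$\sum_{z\in Z_j}a(z,2^{1-j})^p\lesssim\e^p2^{js}.$$
Hence the sum of the diameters of all bad balls is at most $C\e^p\sum_j2^{-j(1-s)/2}\le1/2$. Projecting by $z\mapsto|z|$ shows that the segments contained in no bad ball have total length at least $1/2$.

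Consider such a segment, with midpoint $\xi$ and length $\ell$. For each $j\ge0$ with $2^{-j}>\ell$, the segment and the ball $B(\xi,2^{-j})$ lie in some $B(z,2^{1-j})$ with $z\in Z_j$, and that ball is not bad. Telescoping with \eqref{e:poinc} gives $|u(\xi,\ell)|\lesssim\sum_j2^{-j\sigma}\lesssim1$. So the segment contributes at least $C^{-1}\ell$, and the lemma follows.
\end{proof}

\subsection{Construction of the map}
\begin{proof}[Proof of Theorem \ref{t:D}]
We apply Proposition \ref{p:int} to $(\R^d,\rho)$ with $\lambda=1/2$ and $k\in\Z$. Define $R_k(x)$ by $\Phi(x,R_k(x))=r_k$, and put
$$\Theta_k(x)=e^{u(x,R_k(x))}I=\frac{r_k}{R_k(x)}I.$$
Suppose $\rho(x,y)\le r_k$ and $j\in\{k,k+1\}$. Lemma \ref{l:metric} and \eqref{e:logder} give $|x-y|\lesssim R_k(x)$, and then $R_j(y)\simeq R_k(x)$. By \eqref{e:poinc}, condition \ref{i:var} holds with $\kappa_k(x)=Ca(x,MR_k(x))$ for a suitable constant $M$.

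To check \ref{i:sum}, fix a taut chain and $k>k_0$. Put $B_i=B(x_i,MR_k(x_i))$ for $i\in V_k$. Each $B_i$ lies within $\rho$-distance $Cr_k$ of $x_i$. By tautness and sparseness, these balls have bounded overlap. Let $R_*=R_{k_0}(x_0)$. Then $R_{k_0}(x_i)\simeq R_*$, and all the $B_i$ lie in $B(x_0,CR_*)$. By \eqref{e:logder},
$$R_k(x_i)\gtrsim R_*(r_k/L)^{1+C\e}.$$
Take $\e_0$ so small that $s(1+C\e)\le s':=(1+s)/2<1$. Then \eqref{e:morrey} on $B(x_0,CR_*)$ gives
$$\sum_{i\in V_k}\kappa_k(x_i)^p\lesssim\e^p(L/r_k)^{s'}.$$
Since $\#V_k\le16L/r_k$, H\"older's inequality gives
$$r_k\sum_{i\in V_k}\kappa_k(x_i)\lesssim\e L\,(r_k/L)^{(1-s')/p}.$$
Summing over $k>k_0$ proves \ref{i:sum} with $\kappa=C\e$.

Let $F$ be the map given by Proposition \ref{p:int}. Since $R_{k(x,y)}(x)\simeq|x-y|$, estimates \eqref{e:F} and \eqref{e:poinc} yield
\begin{equation}\label{e:qc}
\big|F(y)-F(x)-e^{u(x,|x-y|)}(y-x)\big|\le C\e\,\Phi(x,|x-y|).
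\end{equation}
Thus $|F(y)-F(x)|=(1+O(\e))\Phi(x,|x-y|)$. It follows that $F$ is continuous, injective and proper. By invariance of domain it is a homeomorphism of $\R^d$. Its linear dilatation is at most $1+C\e$ at every point, so it is quasiconformal and differentiable almost everywhere \cite{Vai71}. At a point of differentiability that is also a Lebesgue point of $u$, \eqref{e:qc} gives $|DF-e^uI|\le C\e e^u$.

Finally, suppose only that $\nabla u\in L^d$. Let $u_N=\max\{-N,\min\{u,N\}\}$. For large $N$, the function $u-u_N$ satisfies \eqref{e:morrey} with $p=d$ and $\e$ as small as we like. The Jacobian of the resulting map is comparable to $e^{d(u-u_N)}$, and hence to $e^{du}$.
\end{proof}

\section{Further questions}
\begin{question}
Does Theorem \ref{t:A} remain true, with a large bi-Lipschitz constant, if $\e^2$ in \ref{i:pack} is replaced by an arbitrary finite constant?
\end{question}
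Theorem \ref{t:DT} allows a large constant in \eqref{e:jones}, so Theorem \ref{t:A} does not contain it. Our proof needs smallness because the error in \eqref{e:F} must be smaller than the main term.

\begin{question}
Can the constant in Theorem \ref{t:B} be bounded in terms of $d$ and $\|D^2f\|_{L^d}$ alone?
\end{question}
We have proved this only for small norm. For large norm, our constant depends on the approximating function $f_1$.

\appendix
\section{Flatness estimates for varifolds}\label{s:app}
Here we prove Proposition \ref{p:varifold}. Write $\vartheta(x,r)=\nu(B(x,r))/(\omega_dr^d)$ and let $T$ denote the approximate tangent plane. By the definition of $H$,
\begin{equation}\label{e:firstvar}
\int\Div_TY\,d\nu=-\int H\cdot Y\,d\nu\quad\text{for all }Y\in C_c^1(B(0,1);\R^n).
\end{equation}
Both $\vartheta$ and $h$ are scale invariant. We use three standard facts about integral varifolds; see \cite{All72} and \cite{Sim83}, and also \cite{Men09} for the first.
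\begin{enumerate}[label=(F\arabic*)]
\item There are $\e_1,c_1>0$ such that $x\in E$ and $h(x,r)\le\e_1$ imply $\vartheta(x,r)\ge c_1$, provided $B(x,r)\subseteq B(0,1)$.
\item A sequence with locally bounded masses and first variations has a subsequence converging to an integral varifold.
\item For a stationary varifold in $B(0,1)$ whose support contains $0$, the ratio $\vartheta(0,t)$ is nondecreasing and at least $1$. If $\vartheta(0,1)=1$, the varifold is a flat disc of multiplicity one. There is $\e_2>0$ such that if $\vartheta(0,1)\le1+\e_2$, then in a ball of fixed radius about $0$ it is a multiplicity one graph with uniform $C^{1,1/2}$ bounds.
\end{enumerate}

\begin{lemma}\label{l:density}
For each $\eta>0$ there are $\e,c''>0$ such that the hypotheses of Theorem \ref{t:C} imply
\begin{equation}\label{e:density}
|\vartheta(x,r)-1|\le\eta\quad\text{and}\quad b\beta_E(x,r)\le\eta
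\end{equation}
for all $x\in E\cap B(0,c'')$ and $0<r\le c''$.
\end{lemma}
\begin{proof}
Consider a sequence of integral varifolds in $B(0,1)$ with bounded mass, with $0$ in their supports, and with $h(0,1)\to0$. By (F2), a subsequence converges to a stationary integral varifold. By (F1), the supports converge locally in Hausdorff distance. Arguing by contradiction with (F3), we find $\e'\in(0,\e_2)$ such that \eqref{e:density} holds whenever $x\in E$, $B(x,2r)\subseteq B(0,1)$, $\vartheta(x,2r)\le1+2\e'$ and $h(x,2r)\le\e'$.

By (F3) there is $\sigma\in(0,1/2)$ such that every stationary integral varifold with $0$ in its support and $\vartheta(0,1)\le1+\e'$ satisfies
$$\nu(\overline B(0,\sigma))\le(1+\e'/2)\omega_d\sigma^d.$$
By monotonicity it also satisfies $\nu(\overline B(0,t))\le(1+\e')\omega_dt^d$ for $t<1$. The same compactness argument now gives $\e\in(0,\e'/2)$ with the following property. If $x\in E$, $B(x,r)\subseteq B(0,1)$, $h(x,r)\le\e$ and $\vartheta(x,r)\le1+\e'$, then
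$$\vartheta(x,\sigma r)\le1+\e'\quad\text{and}\quad\vartheta(x,t)\le1+2\e'\ \text{ for }\sigma r\le t\le r.$$
For small $c''$ and $x\in E\cap B(0,c'')$ we have $\vartheta(x,1-c'')\le(1+\e)(1-c'')^{-d}\le1+\e'$. Iterating gives $\vartheta(x,t)\le1+2\e'$ for all $t\le1-c''$, and the first paragraph applies.
\end{proof}

The decay estimate comes from an approximate mean value property. The idea of obtaining decay of flatness from a weighted monotonicity formula is due to De Philippis, Gasparetto and Schulze \cite{DGS24}.

\begin{proof}[Proof of Proposition \ref{p:varifold}]
We may assume that $\eta$ is small in terms of $n$. Take $\e<\eta$ and $c''<1/5$ as in Lemma \ref{l:density}, and let $c'=c''/2$. It remains to prove the decay estimate. Translate and rescale the ball in question to $B(0,1)$. Then \eqref{e:density} holds for all $x\in E\cap B(0,1)$ and $r\le1$. Write $\beta=\beta(0,1)\le\eta$ and $h=h(0,1)$. We may assume $\beta>0$.

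Let $w:\R^n\to\R^{n-d}$ be an affine map whose linear part has orthonormal rows and whose zero set is an optimal plane for $\beta$. Then $|w|\le\beta$ on $E\cap B(0,1)$. Fix a smooth nonincreasing function $\phi\ge0$ on $[0,\infty)$ that is constant near $0$, is supported in $[0,1]$, and satisfies $\int_{\R^d}\phi(|\xi|)\,d\xi=1$. Put $\phi_t=t^{-d}\phi(\cdot/t)$.

Fix $y\in E\cap B(0,1/4)$. We regard functions of $\varrho=|\xi-y|$ as functions of $\xi\in\R^n$. For $t\le1/2$, \eqref{e:density} and H\"older's inequality give
\begin{equation}\label{e:mass}
\Big|\int\phi_t\,d\nu-1\Big|\le\eta,\qquad\int_{B(y,t)}|H|\,d\nu\lesssim ht^{d-1}.
\end{equation}
Define
$$g(\varrho)=\int_{\beta^2}^{1/2}\phi_t(\varrho)\,\frac{dt}{t},\qquad\varphi(\varrho)=-\int_\varrho^\infty\varrho'g(\varrho')\,d\varrho'.$$
Then $\varphi$ is smooth and supported in $\overline B(y,1/2)$, and $\nabla\varphi=g\,(\xi-y)$. Since $d\,g+\varrho g'=\phi_{\beta^2}-\phi_{1/2}$ and $g'\le0$,
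\begin{equation}\label{e:div}
\Div_T\nabla\varphi=\phi_{\beta^2}-\phi_{1/2}+q,\qquad q=-\frac{g'(\varrho)}{\varrho}\,|\pi_T^\perp(\xi-y)|^2\ge0.
\end{equation}
We also have
$$|\nabla\varphi|\lesssim\int_{\beta^2}^{1/2}t^{1-d}\mathbf 1_{\{\varrho<t\}}\frac{dt}{t},\qquad\varrho|\nabla\varphi|+|\varphi|\lesssim\int_{\beta^2}^{1/2}t^{2-d}\mathbf 1_{\{\varrho<t\}}\frac{dt}{t}.$$

First use $Y=\nabla\varphi$ in \eqref{e:firstvar}. With \eqref{e:mass} and \eqref{e:div}, this gives
$$\int q\,d\nu\le2\eta+Ch\log(1/\beta).$$
Next let $\tilde w$ be a component of $w-w(y)$, and let $v$ be its gradient, a constant unit vector. The field $Y=\tilde w\nabla\varphi-\varphi v$ satisfies $\Div_TY=\tilde w\Div_T\nabla\varphi$. Since $|\tilde w|\le\varrho$, we have $\int|H||Y|\,d\nu\lesssim h$. Since also $|\tilde w|\le2\beta$ on $E\cap B(0,1)$, equations \eqref{e:firstvar} and \eqref{e:div} give
$$\Big|\int\tilde w\,\phi_{1/2}\,d\nu\Big|\le2\beta^2+2\beta\int q\,d\nu+Ch\lesssim\eta\beta+h.$$
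Here we used $\beta\le\eta$ and $\beta\log(1/\beta)\le1$.

Now define, for all $y\in B(0,1/4)$,
$$m(y)=\int w(\xi)\,\phi_{1/2}(|\xi-y|)\,d\nu(\xi).$$
The last estimate and \eqref{e:mass} show that $|w-m|\lesssim\eta\beta+h$ on $E\cap B(0,1/4)$. The function $m$ is smooth, with $|Dm|+|D^2m|\lesssim\beta$. By Taylor's formula, the affine map $w^*(y)=w(y)-m(0)-Dm(0)y$ satisfies
$$|w^*|\lesssim\tau^2\beta+\eta\beta+h\quad\text{on }E\cap B(0,\tau)$$
for any $\tau<1/4$. Its linear part is within $C\beta\le1/2$ of that of $w$. Its zero set is therefore a $d$-plane $P^*$, and $\dist(\cdot,P^*)\le2|w^*|$. Hence
$$\beta(0,\tau)\le C(\tau+\eta/\tau)\beta+Ch/\tau.$$
Choose $\tau$ with $C\tau\le1/4$, and then require $C\eta/\tau\le1/4$.
\end{proof}

\end{document}
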